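# Closed G₂-manifolds and Type IIA manifolds with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented group is the fundamental group of infinitely many compact 7-manifolds that have a closed G₂-structure but no torsion-free one. For the trivial group this settles an open problem. We also prove that every finitely presented group is the fundamental group of a compact Type IIA six-manifold, and that infinitely many simply connected Type IIA manifolds have b₃ = 0.

## 1. Introduction

A main motivation for the symplectic Hodge theory of Tseng–Yau and Tseng–Wang [TY1, TY2, TW] is the Type IIA system on a symplectic six-manifold $(N,\omega)$:
$$d\,\mathrm{Re}\,\Omega=0,\qquad dd^\Lambda(e^{-2f}\,\mathrm{Im}\,\Omega)=\text{Lagrangian sources}.$$
Here $\Omega$ is a nowhere vanishing $(3,0)$-form for an $\omega$-compatible almost complex structure. A pair $(\omega,\rho=\mathrm{Re}\,\Omega)$ satisfying the first equation is a *Type IIA structure* [FPPZ]. Equivalently, $\rho$ is closed, primitive and positive. Positivity is an open condition among primitive forms.

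The system lifts to seven dimensions (compare [AS]). There it becomes the equations $d\varphi=d{*\varphi}=0$ for a *torsion-free* G₂-structure $\varphi$, and the sources become the fixed set of a circle action. A G₂-structure with $d\varphi=0$ is called *closed*.

Type IIA structures and closed G₂-structures are the initial data for the Type IIA flow [FPPZ] and for Bryant's Laplacian flow [Br]. A basic question is which manifolds carry them, and whether their topology is restricted in the way that special holonomy is. For symplectic versus Kähler manifolds, the corresponding question was answered by Thurston, McDuff and Gompf [Go].

### Previous results

Fernández [Fe] found a nilmanifold with a closed G₂-structure and no torsion-free one. Examples with $b_1=1$ were constructed by Fernández–Fino–Kovalev–Muñoz [FFKM] and Martín-Merchán [M1]. Whether a simply connected example exists is stated as an open problem in [M2]. That paper constructs finitely many new simply connected closed G₂-manifolds, but they satisfy all the known necessary conditions for holonomy G₂.

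Fine and Panov [FP] constructed symplectic six-manifolds with $c_1=0$ and arbitrary fundamental group, and simply connected ones with $b_3=0$. Their theorem does not provide a closed form $\mathrm{Re}\,\Omega$. The non-Kähler compact Type IIA manifolds that I know of in the literature have infinite fundamental group. They include nilmanifolds, solvmanifolds and twistor spaces [CT, TV, Xu, PR].

### New results

**Theorem A.** *Let $G$ be a finitely presented group and $k\ge 1$. There is a compact connected 7-manifold $M$, without boundary, such that*

1. *$M$ has a closed G₂-structure;*
2. *$\pi_1(M)\cong G$;*
3. *$H^2(M;\mathbb R)$ contains a $k$-dimensional subspace on which the cup product vanishes.*

*If $k>b_1(G)$, then no compact 7-manifold with the real cohomology ring of $M$ has a torsion-free G₂-structure.*

In particular, there are infinitely many homotopy types of simply connected compact 7-manifolds with a closed G₂-structure and no torsion-free one.

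**Theorem B.** *Every finitely presented group is the fundamental group of a compact six-manifold with a Type IIA structure. There are simply connected compact Type IIA manifolds with $b_3=0$ and $b_2$ arbitrarily large.*

A simply connected compact Kähler threefold with $c_1=0$ has $b_3\geq2$. The stationary points of the source-free Type IIA flow are Ricci-flat Kähler [FPPZ]. So on the simply connected manifolds of Theorems A and B, the respective flows have initial data but no stationary points. We do not solve the full Type IIA system, and we do not claim that $|\rho|$ is constant in Theorem B.

Theorem A is the main result. It does not follow from Theorem B, since taking the product with a circle adds a factor $\mathbb Z$ to $\pi_1$.

### Method and credit

A $T^2$-invariant closed G₂-structure over $T^4\times\mathbb R$ can be described by a pair of 2-forms moving along straight lines. We show that inserting Lagrangian sources lets these lines bend, in a way that allows them to stop and to return to their starting point. This yields pieces that kill prescribed loops, and pieces that close off the cusps of finite-volume quotients of Bryant's homogeneous example [Br, Example 1].

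The returning paths are modelled on McDuff's non-Hamiltonian circle action [Mc]. The bends use the Gibbons–Hawking ansatz, as in the necks of [HSVZ]. The idea of obtaining all groups from covers of a figure eight comes from Panov–Petrunin [PP]. Theorem B uses the orbifolds of Fine–Panov. Its new ingredient is a resolution that preserves the Type IIA condition, based on the Tseng–Yau operator $\partial_+\partial_-$.

## 2. An ansatz

On $\mathbb R^4$ write $e^i=dx_i$ and $e^{ij}=e^i\wedge e^j$. For 2-forms define $\alpha\cdot\beta$ by $\alpha\wedge\beta=(\alpha\cdot\beta)e^{1234}$. This pairing has signature $(3,3)$. Put
$$\tau_1=e^{12}+e^{34},\qquad \tau_2=e^{13}+e^{42},\qquad \tau_3=e^{14}+e^{23}.$$
Call a triple of 2-forms *positive* if it is obtained from $(\tau_1,\tau_2,\tau_3)$ by a linear change of coordinates and a matrix in $GL^+(3,\mathbb R)$. Cyclic permutations preserve positivity. We use the following standard linear algebra (see [Do, Jo]).

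* **(L1)** If $(\sigma_i)$ is a positive triple, $\xi_1,\xi_2,\xi_3$ are three complementary covectors, and $c>0$, then $\sum\xi_i\wedge\sigma_i-c\,\xi_1\wedge\xi_2\wedge\xi_3$ is a G₂-form.
* **(L2)** If $\alpha\cdot\beta=0$ and $\alpha\cdot\alpha=\beta\cdot\beta>0$, then $\alpha+i\beta$ has type $(2,0)$ for a unique complex structure. The triple $(\kappa,\alpha,\beta)$ is positive exactly when $\kappa$ tames this complex structure. Hence, if $\sigma_1,\sigma_2$ span a positive definite plane, the forms $\sigma_3$ completing them to a positive triple make up a nonempty open convex set.
* **(L3)** If $\Omega$ is a complex volume form on $(\mathbb R^6,J)$, then $\mathrm{Re}\,\Omega+d\mu\wedge\kappa$ is a G₂-form on $\mathbb R^6\times\mathbb R_\mu$ exactly when $\kappa$ or $-\kappa$ tames $J$.

Let $X$ be a 4-torus. Let $\theta_1,\theta_2$ be connection forms of period 1 on circle bundles over $X$, with constant curvatures $F_j=d\theta_j$. Let $\sigma_i(\mu)$ be a positive triple of constant 2-forms on $X$ depending on a parameter $\mu$. On the product of the $T^2$-bundle with an interval, put
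$$\varphi=\theta_1\wedge\sigma_1+\theta_2\wedge\sigma_2+d\mu\wedge\sigma_3-\theta_1\wedge\theta_2\wedge d\mu. \tag{1}$$
This is a G₂-structure by (L1). Differentiating shows that it is closed exactly when
$$\sigma_1'=F_2,\qquad \sigma_2'=-F_1,\qquad F_1\cdot\sigma_1+F_2\cdot\sigma_2=0. \tag{2}$$
There is no equation for $\sigma_3$. By (L2) we can interpolate between any two choices of it, and we do so without comment when gluing.

**Definition.** A *trajectory* is a continuous piecewise affine path $(\sigma_1(\mu),\sigma_2(\mu))$ of constant 2-forms on $X$, defined on a compact interval, with these properties.

* The two forms always span a positive definite plane.
* On each affine piece, $\sigma_1'$ and $\sigma_2'$ are integral, and $\sigma_1'\cdot\sigma_2=\sigma_1\cdot\sigma_2'=0$.
* At each break, just one derivative $\sigma_j'$ jumps. The jump is $-C$, where $C\cdot C=0$ and $C\cdot\sigma_j>0$. Near the break, the other form is a scalar multiple of a fixed form orthogonal to $C$.

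We call such a break a *kick of $\sigma_j$ by $C$*. Each affine piece solves (2). If $\sigma$ is a trajectory and $R>0$, then $\sigma^R(\mu)=R\sigma(\mu/R)$ is a trajectory with the same kicks.

## 3. Realising trajectories

**Proposition 1.** *Let $\sigma$ be a trajectory. For all large $R$ there is a compact 7-manifold $Y$ with two boundary components and a closed G₂-structure. Near the boundary, this structure has the form (1) for the first and last pieces of $\sigma^R$. The initial connections may be prescribed, subject to (2). Moreover:*

*(a) Each boundary component surjects onto $\pi_1(Y)$. If only $\sigma_2$ is kicked, projection to the $\theta_2$-bundle over $X$ is an isomorphism on $\pi_1$. If both forms are kicked, projection to $X$ is an isomorphism on $\pi_1$.*

*(b) Suppose $\sigma_2$ has kicks by $C'$ and $C''$ with $C'\cdot C''\ne0$. Then the final $\theta_1$ can be made isomorphic to any connection with the same curvature. The same holds with the indices 1 and 2 exchanged.*

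*Proof.* The substitution $(\theta_1,\theta_2,\sigma_1,\sigma_2)\mapsto(\theta_2,-\theta_1,\sigma_2,-\sigma_1)$ preserves (1) and the definition of a trajectory. For large $R$ the breaks of $\sigma^R$ are far apart. It therefore suffices to realise one kick of $\sigma_2$ by $C$, at $\mu=0$, within the interval $-1\le\mu\le1$.

On this interval, continue the incoming affine piece of $\sigma^R$. It has the form
$$\sigma_1=s(\mu)\hat\sigma,\qquad \sigma_2=R\kappa+O(1).$$
Here $s>0$, the forms $\hat\sigma$ and $\kappa$ are independent of $R$, and $C\cdot\hat\sigma=0<C\cdot\kappa$.

*Step 1: coordinates.* Complete $\hat\sigma,\kappa$ to a positive triple $(\hat\sigma,\kappa,\eta)$. Add multiples of $\kappa$ and then of $\hat\sigma$ to $\eta$, and rescale it, so that
$$\eta\cdot C=\eta\cdot\hat\sigma=0,\qquad \eta\cdot\eta=\hat\sigma\cdot\hat\sigma.$$
By (L2), $\eta+i\hat\sigma$ defines a complex structure $I$ on $X$, tamed by $\kappa$.

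The form $C$ has type $(1,1)$, has square zero, and satisfies $C\cdot\kappa>0$. Hence $C=dy_1\wedge dy_2$ for a complex linear function $y_1+iy_2$. Since $C$ is integral, its kernel is tangent to a 2-torus. The quotient of $X$ by this torus is an elliptic curve $E$, and $m=\int_EC$ is a positive integer.

Write $\eta+i\hat\sigma=(dy_1+i\,dy_2)\wedge(\beta+i\alpha)$ with constant real 1-forms $\alpha,\beta$. Put
$$y_3=\mu,\qquad \xi_1=s\alpha,\qquad \xi_2=s\beta,\qquad \xi_3=\theta_2.$$
Let $*$ be the Euclidean Hodge star in $(y_1,y_2,y_3)$. Then
$$\varpi:=\sigma_1-\theta_2\wedge d\mu=\sum_i dy_i\wedge\xi_i,\qquad s\,d\mu\wedge\eta=\xi_1\wedge *dy_1+\xi_2\wedge *dy_2.$$
The form $\varpi$ is closed by (2). Each $\xi_i\wedge *dy_i$ is closed as well. For $i=3$ this uses $F_2\wedge C=\sigma_1'\wedge C=0$.

*Step 2: the potentials.* Choose distinct points $p_1,\dots,p_m\in E\times\{0\}$. Fourier expansion on $E$ gives a function $V$ on $E\times\mathbb R$ with $\Delta V=-\sum\delta_{p_j}$ whose average over $E$ is $\bar V=-\max(\mu,0)$. Near $p_j$ it equals $1/(4\pi r)$ plus a smooth function, where $r$ is the distance to $p_j$.

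Let $V_0=V-\bar V$. Choose $\chi(\mu)$ supported in $(-1,1)$ and equal to 1 on $[-\frac12,\frac12]$. Define
$$U=\bar V+\chi V_0,\qquad W=\begin{cases}V,&|\mu|\le\frac12,\\ \chi\bar V-\Delta_E^{-1}\partial_\mu^2(\chi V_0),&\mu\ne0.\end{cases}$$
Here $\Delta_E^{-1}$ acts on functions of mean zero. The two formulas for $W$ agree on the overlap, because $V_0$ is harmonic for $\mu\neq0$.

Both functions are bounded below and smooth away from the $p_j$, and there they satisfy $\Delta_EW+\partial_\mu^2U=0$. Near $\mu=-1$ we have $U=W=0$. Near $\mu=1$ we have $U=-\mu$ and $W=0$.

It follows that
$$f=-(\partial_1W\,{*dy_1}+\partial_2W\,{*dy_2}+\partial_3U\,{*dy_3})$$
is closed. Its period is 1 on a small sphere around each $p_j$ and 0 on $E\times\{-1\}$. These cycles generate the second homology of $(E\times[-1,1])\setminus\{p_j\}$. So $f$ is the curvature of a connection $A$ on a circle bundle over this space. After tensoring with a flat connection, we may assume that $A$ is trivial near $\mu=-1$.

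*Step 3: the closed form.* Let $\tilde\theta_1=\theta_1+A$ be the tensor product connection. For a constant $h$, define
$$\tilde\varphi=\tilde\theta_1\wedge\sigma_1+\theta_2\wedge(\sigma_2+UC)+(h+sW)\,d\mu\wedge\eta-\tilde\theta_1\wedge\theta_2\wedge d\mu. \tag{3}$$
In local trivialisations, this differs from the closed form (1) with $\sigma_3=h\eta$ by
$$A\wedge\varpi+W(\xi_1\wedge *dy_1+\xi_2\wedge *dy_2)+U\,\xi_3\wedge *dy_3 .$$
The derivative of this difference is
$$f\wedge\varpi+dy_1\wedge dy_2\wedge dy_3\wedge(\partial_1W\,\xi_1+\partial_2W\,\xi_2+\partial_3U\,\xi_3)=0.$$
So $\tilde\varphi$ is closed.

The form $C$ is semipositive for $I$, and $U$ has a lower bound independent of $R$. Hence $\sigma_2+UC$ tames $I$ everywhere once $R$ is large. Then choose $h$ so that $h+sW>0$. By (L1) and (L2), $\tilde\varphi$ is a G₂-structure away from the $p_j$.

Near $\mu=-1$ it is the incoming structure. Near $\mu=1$ it has the form (1), with $F_1$ replaced by $F_1+C$ and $\sigma_2$ replaced by $\sigma_2-\mu C$. This is the outgoing structure.

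*Step 4: smooth extension.* Over a punctured ball around $p_j$, the bundle carrying $A$ is the Hopf bundle, the restriction of the quadratic map $\mathbb C^2\to\mathbb R^3$. Fill it in by adding the origin of $\mathbb C^2$. This adds a 3-torus over each $p_j$, namely the $\theta_2$-bundle over a fibre of $X\to E$, and produces a smooth compact manifold.

Locally $\tilde\theta_1=\theta_H+\gamma$. Here $\theta_H$ is the Hopf connection, with $d\theta_H=-{*d}(4\pi r)^{-1}$, and $\gamma$ is a smooth 1-form on $X\times[-1,1]$. The forms
$$\omega_i=\theta_H\wedge dy_i+(4\pi r)^{-1}{*dy_i}$$
are the Gibbons–Hawking expression for the flat hyperkähler triple on $\mathbb C^2$. They extend smoothly over the origin as a positive triple. Formula (3) becomes
$$\tilde\varphi=\sum_i\xi_i\wedge\omega_i+\theta_2\wedge\sigma_2+(\text{smooth terms, each containing some }dy_i).$$
So $\tilde\varphi$ extends smoothly.

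The pullbacks of the $dy_i$ vanish at the added points. Since $\sigma_2$ tames $I$, it restricts to a positive multiple of $\beta\wedge\alpha$ on the fibres of $X\to E$. At the added points we therefore have
$$\tilde\varphi=\sum_i\xi_i\wedge\omega_i-c\,\xi_1\wedge\xi_2\wedge\xi_3,\qquad c>0.$$
This is a G₂-form by (L1).

*Step 5: (a) and (b).* The piece just built maps to the $\theta_2$-bundle $N$ over $X\times[-1,1]$. This map is a circle bundle away from a set of codimension 4 upstairs and codimension 3 downstairs, and its fibre is null-homotopic. So it induces an isomorphism on $\pi_1$. Each boundary component surjects onto this group, with kernel generated by the $\theta_1$-circle. Van Kampen's theorem gives (a).

We may translate $U$, $W$ and $A$ by any element of $E$. This leaves the incoming connection unchanged. Near $\mu=1$ the curvature of $A$ is the area form $C$ of $E$, so translations change the outgoing connection by an arbitrary flat connection pulled back from $E$. If $C'\cdot C''\neq0$, then $H^1(X;\mathbb R)=H^1(E';\mathbb R)\oplus H^1(E'';\mathbb R)$. This gives (b). ∎

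**Remark.** In this construction $(N,\varpi)$ is symplectic, and the added tori form a Lagrangian submanifold $\Sigma\subset N$. Write $\tilde\varphi=\tilde\theta_1\wedge\varpi+\varrho$ and $L=\varpi\wedge\,$. Off $\Sigma$ we have $L^{-1}d\varrho=-d\tilde\theta_1$, and the distributional derivative of this 2-form is $\pm\delta_\Sigma$. So kicks are Lagrangian sources for the operator $dL^{-1}d$, which is $\partial_+\partial_-$ on primitive forms, as in [TW, §7].

## 4. Plugs, caps, and the simply connected case

A *flat cylinder* is $T^6\times(\text{interval})$ with the form $\rho+d\mu\wedge\kappa$. Here $\rho=\mathrm{Re}\,\Omega$ for a constant complex structure $J$ and a constant complex volume form $\Omega$, and $\kappa$ is a constant form taming $J$. By (L3), flat cylinders with the same $\rho$ and $J$ can be joined by interpolating $\kappa$.

**Proposition 2 (plugs).** *Suppose $\rho$ has rational periods, and let $v\in\pi_1(T^6)$ be primitive. For all large $R$ there is a compact closed G₂-cobordism whose incoming and outgoing ends are both flat cylinders for $(R\rho,J)$. Its fundamental group is $\pi_1(T^6)/\langle v\rangle$, and both ends induce the quotient map.*

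*Proof.* By Hitchin's formula [Hi], $J$ is a real multiple of the rational endomorphism $u\mapsto\iota_u\rho\wedge\rho$, where 5-forms are identified with vectors. So $v$ and $Jv$ are tangent to a 2-torus. Let $v,v'$ be a basis of its lattice, and let $X$ be the quotient 4-torus with its complex orientation.

Let $\theta_1,\theta_2$ be the constant 1-forms dual to $v,v'$ that vanish on a $J$-invariant complement. Choose the sign of $v'$ so that $-\theta_1\wedge\theta_2$ is positive on $(v,Jv)$. Then
$$\rho=\theta_1\wedge\sigma_1+\theta_2\wedge\sigma_2,\qquad \sigma_1=\iota_v\rho,\quad\sigma_2=\iota_{v'}\rho .$$
The forms $\sigma_1,\sigma_2$ are rational forms on $X$ spanning a positive definite plane. By (L3) and our choice of sign, (1) is a flat cylinder for $(\rho,J)$.

We claim that there are integral null vectors $C',C''\in\sigma_1^\perp$ such that
$$C'\cdot\sigma_2>0,\qquad C''\cdot\sigma_2>0,\qquad C'\cdot C''>0,$$
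and such that $\sigma_1,\sigma_2,C'+C''$ span a positive definite 3-space. The space $\sigma_1^\perp$ has signature $(2,3)$. In it, choose orthogonal vectors $n_1,n_2,n_3$ with squares $1,1,-2$, where $n_1$ is a positive multiple of the projection of $\sigma_2$. The null vectors $n_1+n_2\pm n_3$ satisfy these conditions, which are open. Null lines in $\sigma_1^\perp$ correspond to Lagrangian planes of the rational symplectic form $\sigma_1$, so rational null vectors are dense in the null cone. Approximating and clearing denominators proves the claim.

Keep $\sigma_1$ constant and let $\sigma_2$ start at rest. Kick it by $C'$ at time 0 and by $C''$ at a small time $\varepsilon$. Up to an error $O(\varepsilon)$, it then follows the path $\sigma_2-\mu(C'+C'')$. Fix $T$ so large that this path pairs negatively with both $C'$ and $C''$ at time $T$. Kick by $-C'$ at time $T$ and by $-C''$ at time $T+\varepsilon$. Now $\sigma_2$ is at rest again, and for small $\varepsilon$ we have a trajectory.

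Follow this trajectory by its time reversal. Reversing time does not change the jumps of the derivative, so the result is again a trajectory. It starts and ends at rest at $(\sigma_1,\sigma_2)$.

Apply Proposition 1. By (b), we can make the final $\theta_1$ isomorphic to the initial one, while $\theta_2$ is unchanged. So the two ends carry the same flat structure. Part (a) gives the fundamental group. ∎

Let $\Lambda\subset\mathbb Z[i]$ have finite index. Put $z=x_1+ix_2$ and $w=x_3+ix_4$, and set
$$X_\Lambda=\mathbb C_z/\Lambda\times\mathbb C_w/\mathbb Z[i],\qquad T^6=X_\Lambda\times(\mathbb R/\mathbb Z)^2_{t_1,t_2}.$$
A *standard cylinder* is the flat cylinder given by (1) with $\theta_j=dt_j$ and
$$\sigma_1=q\,e^{31}+q'e^{24},\qquad\sigma_2=p\,e^{12}+p'e^{34},\qquad\sigma_3=\tau_3, \tag{4}$$
where $p,p',q,q'>0$. This triple is positive, since varying the coefficients deforms it through definite triples to $(-\tau_2,\tau_1,\tau_3)$.

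**Lemma 3 (caps).** *Either end of a standard cylinder can be closed by a compact manifold with a closed G₂-structure. The map from $\pi_1(T^6)$ to the fundamental group of this cap is onto, and its kernel is generated by the $x_3$, $x_4$ and $t_1$ circles.*

*Proof.* Put $(\xi_1,\xi_2,\xi_3)=-(e^1,e^2,dt_2)$ and $(f^0,f^1,f^2,f^3)=(d\mu,e^4,e^3,dt_1)$. Then $\varphi=\sum\xi_i\wedge\nu_i-p\,\xi_1\wedge\xi_2\wedge\xi_3$, where
$$\nu_1=f^{01}+qf^{23},\qquad \nu_2=f^{02}+q'f^{31},\qquad \nu_3=f^{03}+p'f^{12}.$$
This is a constant positive triple on $T^3\times\mathbb R$. After applying a matrix in $GL^+(3,\mathbb R)$, it consists of a flat Kähler form and the real and imaginary parts of a holomorphic volume form.

Let $Q$ be the minimal resolution of the eight singular points of $(T^3\times\mathbb R)/\pm1$. As in the Kummer construction [Jo], the holomorphic volume form lifts to $Q$ without zeros. Gluing in small Eguchi–Hanson potentials gives a Kähler form on $Q$ equal to the flat one away from the exceptional curves. So $Q$ has a closed positive triple equal to $(\nu_i)$ outside a compact set.

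The space $Q$ is simply connected, because $\mathbb Z^3\rtimes\{\pm1\}$ is generated by elements with fixed points. Its end can be identified with either end of $T^3\times\mathbb R$. By (L1), the product of a truncation of $Q$ with the $(x_1,x_2,t_2)$-torus is the required cap. ∎

**Lemma 4 (the obstruction).** *Suppose a compact 7-manifold $M$ contains $k+1$ consecutive plugs for the same vector $v$, joined by cylinders. Then $H^2(M;\mathbb R)$ has a $k$-dimensional subspace on which the cup product vanishes. In a compact manifold with a torsion-free G₂-structure, any such subspace has dimension at most $b_1$.*

*Proof.* Choose a constant 1-form $\theta$ on $T^6$ with $\theta(v)=1$. On the $j$-th joining cylinder, let $\chi_j(\mu)$ increase from 0 to 1 and be constant near the ends. Extend $a_j=d\chi_j\wedge\theta$ by zero to $M$. These forms are closed, and $a_i\wedge a_j=0$ for all $i,j$.

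The loop $v$ bounds a singular disc in each of the two plugs adjacent to the $j$-th cylinder. Joining these discs by an annulus gives a 2-cycle $S_j$ with $\int_{S_j}a_i=\pm\delta_{ij}$. So the classes $[a_1],\dots,[a_k]$ are independent.

For a torsion-free G₂-structure $\varphi$ on a compact manifold, $H^2=H^2_7\oplus H^2_{14}$ with $\dim H^2_7=b_1$, and the quadratic form $\int a\wedge a\wedge\varphi$ is definite on $H^2_{14}$ [Jo, §10.2]. A subspace with vanishing products therefore meets $H^2_{14}$ only in zero. ∎

**Proof of Theorem A for $G=1$.** Take a standard cylinder with $\Lambda=\mathbb Z[i]$ and $p=p'=q=q'=R$, where $R$ is large. Insert plugs for the $x_1$, $x_2$ and $t_2$ circles, and $k+1$ plugs for the $t_1$ circle. Cap both ends. The result is simply connected by van Kampen's theorem, and Lemma 4 applies. ∎

## 5. Closing hyperbolic cusps

Identify hyperbolic space $\mathbb H^3$ with the positive Hermitian forms of determinant one on $\mathbb C^2$. In upper half-space coordinates, the point $(z,t)$ is the form $t^{-1}|\zeta-zw|^2+t|w|^2$, where $(\zeta,w)\in\mathbb C^2$.

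Put $\theta_1+i\theta_2=d\zeta-z\,dw$. The Kähler forms of these Hermitian forms define a tautological 2-form on $\mathbb H^3\times\mathbb C^2$:
$$u=t^{-1}\theta_1\wedge\theta_2+t\,e^{34}.$$
It is invariant under $SL(2,\mathbb C)\ltimes\mathbb C^2$. So is the hyperbolic volume form, and hence so is the closed form
$$\varphi_B=du+t^{-3}dt\wedge e^{12}.$$

We have $d\theta_1+i\,d\theta_2=-(\tau_2+i\tau_3)$. With $\mu=-1/t$, the form $\varphi_B$ is therefore (1) with
$$\sigma_1=|\mu|(e^{14}+e^{23}),\qquad \sigma_2=|\mu|(e^{31}+e^{24}),\qquad \sigma_3=t^{-1}e^{12}+t^2e^{34}. \tag{5}$$
Since $\sigma_1+i\sigma_2=-i|\mu|\,dz\wedge dw$, this triple is positive by (L2). So $\varphi_B$ is an invariant closed G₂-structure on the homogeneous space of Bryant's example. For $R>0$ and $\mu=-R/t$, the form $R\varphi_B$ is also of type (1), with the same formulas for $\sigma_1$ and $\sigma_2$.

Call $\Gamma\subset SL(2,\mathbb Z[i])$ *good* if it is torsion-free, has finite index, and its cusp stabilisers consist of unipotent matrices. For good $\Gamma$, the form $\varphi_B$ descends to the $T^4$-bundle
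$$M_\Gamma=\Gamma\backslash(\mathbb H^3\times\mathbb C^2/\mathbb Z[i]^2),\qquad \pi_1(M_\Gamma)=\mathbb Z[i]^2\rtimes\Gamma.$$

Since $\mathbb Z[i]$ is a principal ideal domain, $SL(2,\mathbb Z[i])$ moves any cusp to $t=\infty$. Its stabiliser then acts by $(z,\zeta,w)\mapsto(z+\lambda,\zeta+\lambda w,w)$, with $\lambda$ in a finite-index subgroup $\Lambda\subset\mathbb Z[i]$. The cross-section of the corresponding end of $M_\Gamma$ is a $T^2$-bundle over $X_\Lambda$ with connection $(\theta_1,\theta_2)$.

**Lemma 5.** *For every rational $r>0$, there is a trajectory on $X_\Lambda$ that agrees with (5) up to $\mu=-r$ and ends at rest at a pair (4) with rational coefficients. Each of the two forms has a pair of kicks with nonzero product.*

*Proof.* Let $a,b,a',b'$ be integral forms with $a\cdot a'=b\cdot b'=1$ and all other products zero. Suppose a form moves as $(r-T)(a+a')$, where $T$ denotes time. Apply four kicks:

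| time $T$ | $0$ | $\varepsilon$ | $r/2$ | $(r+\varepsilon)/2$ |
|---|---|---|---|---|
| kick | $a-b$ | $a'-b'$ | $b-2a$ | $b'-2a'$ |

Each kick is null, and the first two have product 2. The form comes to rest at $\frac r2b+\frac{r-\varepsilon}2b'$.

In the limit $\varepsilon=0$, the path on $0\le T\le r/2$ is $(r-2T)(a+a')+T(b+b')$. It has positive square, and its products with the four kicks, at their respective times, are $r,r,r/2,r/2$. So the required inequalities hold for small rational $\varepsilon>0$.

Apply this first to $\sigma_2$, starting at $\mu=-r$, with
$$(a,a',b,b')=(e^{31},e^{24},e^{12},e^{34}).$$
These four forms are orthogonal to $\sigma_1=|\mu|\tau_3$. The process ends before $\mu=-r/4$, with $\sigma_2=pe^{12}+p'e^{34}$.

Then apply it to $\sigma_1$, starting at $\mu=-r/4$, with $r/4$ in place of $r$ and
$$(a,a',b,b')=(e^{14},e^{23},e^{31},e^{24}).$$
These four forms are orthogonal to the now constant $\sigma_2$. We end at (4). ∎

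**Proposition 6.** *Let $\Gamma$ be good, and let $v_1,\dots,v_l$ be primitive elements of cusp subgroups. Then Theorem A holds for $G=\Gamma/\langle\!\langle v_1,\dots,v_l\rangle\!\rangle$.*

*Proof.* Give $M_\Gamma$ the form $R\varphi_B$. Truncate its finitely many ends inside disjoint cusp neighbourhoods. To each boundary component attach the cobordism given by Lemma 5 and Proposition 1. By Proposition 1(b), we can make both final connections trivial. Each end is then a standard cylinder whose 3-form is $R$ times a fixed rational form.

For each $v_j\in\Lambda\subset\pi_1(T^6)$, attach a plug at the corresponding end. At one end, also attach $k+1$ plugs for the $t_1$ circle. Finally, cap every end. Only finitely many trajectories occur, so one large $R$ works for all of them. We obtain a compact manifold $M$ with a closed G₂-structure.

By Proposition 1(a), the first cobordism at each end kills the two $\zeta$-circles. The cap kills the two $w$-circles. Together they kill the fibre group $\mathbb Z[i]^2$, and they impose no relation on $\Lambda$. The plugs kill the $v_j$. Van Kampen's theorem gives $\pi_1(M)\cong G$, and Lemma 4 gives the remaining claims. ∎

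## 6. Every group occurs

Consider the figure eight with loops $x,y$. A *closed lift* of a loop to a finite cover means a connected component of the pullback of the cover to that loop.

**Lemma 7.** *For every finitely presented group $G$ there is a connected cover $\Delta$ of the figure eight, of some finite degree $n$, such that $G$ is obtained from $\pi_1(\Delta)$ by killing some closed lifts of the loops $x$ and $yx^j$, $0\le j<n$.*

*Proof.* Choose a presentation in which no generator occurs twice in any one relator. Such a presentation comes from a finite simplicial complex by collapsing a spanning tree. Let $D$ be the set of generators and their formal inverses.

We first embed $D$ in $\mathbb Z/n$, with $n$ prime, so that every cyclic order on $D$ is the order in which some progression $0,j,2j,\dots$ visits $D$. Choose an integer $b>|D|$, and place the elements of $D$ at $1,b,\dots,b^{|D|-1}$. Given an ordering of $D$, the numbers $\alpha\in(0,1)$ for which the fractional parts of the $b^i\alpha$ are distinct and occur in that order contain an interval. To see this, prescribe the first $|D|$ digits of $\alpha$ in base $b$. For a large prime $n$, each of these finitely many intervals contains a fraction $c/n$. The progression with $j=c^{-1}\bmod n$ reaches $b^i$ at time $cb^i\bmod n$, so it visits $D$ in the given order.

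Define $\Delta$ by an action on $\mathbb Z/n$. The loop $x$ adds 1. The loop $y$ exchanges each $d\in D$ with its formal inverse $\bar d$ and fixes all other points. Kill the unique closed lift of $x$ and all closed lifts of $y$. What remains is the free group on the generators, and the $y$-edge starting at $d$ represents the letter $d$.

Let $d_1\cdots d_r$ be a relator. The $2r$ symbols $d_i,\bar d_i$ are distinct. So we can choose $j$ such that $d_{i+1}$ immediately follows $\bar d_i$ in the induced cyclic order on $D$, with indices taken modulo $r$. The closed lift of $yx^j$ starting at $d_1$ then reads exactly $d_1\cdots d_r$. Kill one such lift for each relator. ∎

**Proposition 8.** *Every finitely presented group is the quotient of a good group by the normal closure of finitely many primitive elements of cusp subgroups.*

*Proof.* *Step 1: an arithmetic link.* Take $n$ from Lemma 7. Let $S=T^2\setminus\{0\}$, which retracts to the figure eight. The classes
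$$x,\ y,\ yx,\ \dots,\ yx^{n-1}$$
are represented by straight simple closed curves, and cyclically consecutive curves meet once. Place these curves at successive heights in $S\times S^1$, and let $B_0$ be their complement. Thus $B_0$ is the complement of a link of straight circles in $T^3$.

The manifold $B_0$ has a complete hyperbolic structure made of regular ideal octahedra [PPR, §4]. We recall the reason. Cut the slab between two consecutive curves into a cube, with one curve bisecting the bottom face and the other bisecting the top face. Collapsing these two segments and the four vertical edges gives an ideal octahedron. After the sides are reglued, the top and bottom are totally geodesic thrice-punctured spheres, and adjacent slabs are glued along them.

The orientation-preserving symmetry group of the tessellation of $\mathbb H^3$ by regular ideal octahedra is $PGL(2,\mathbb Z[i])$. So $\pi_1(B_0)$ is a finite-index subgroup of this group.

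*Step 2: making it good.* Let $B_1$ and $B_2$ be the preimages of $B_0$ under multiplication by 2 and by 4 on $T^3$.

The subgroup $PSL(2,\mathbb Z[i])$ has index two in $PGL(2,\mathbb Z[i])$. It contains every parabolic element, since we may divide a representing matrix by its repeated eigenvalue, which is a unit. The resulting character $\pi_1(B_0)\to\mathbb Z/2$ therefore kills all meridians. So it factors through $\pi_1(T^3)$ and vanishes on $\pi_1(B_1)$. A torsion-free discrete subgroup of $PSL(2,\mathbb C)$ lifts to $SL(2,\mathbb C)$ [Cu]. Hence $\pi_1(B_0)$ has a lift, and this lift sends $\pi_1(B_1)$ into $SL(2,\mathbb Z[i])$.

Every meridian has trace $\pm2$. Each component of the link defining $B_0$ has four parallel preimages in the link defining $B_1$, and their meridians have the same trace. So the union of the components with meridian trace $-2$ is zero in $H_1(T^3;\mathbb Z/2)$. Intersection with a bounding 2-chain gives a character $\pi_1(B_1)\to\{\pm1\}$ that is $-1$ on their meridians and $+1$ on the other meridians. Multiply the lift by this character. All meridians are now unipotent.

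A peripheral subgroup $\langle m,\ell\rangle$ of $B_1$, with meridian $m$ and longitude $\ell$, meets $\pi_1(B_2)$ in $\langle m,\ell^2\rangle$. This group is unipotent. So $\pi_1(B_2)$ is good, and so are its finite-index subgroups.

*Step 3: the quotient.* The manifold $B_2$ is the complement of a link in $S\times S^1$. This link contains vertical circles, and it contains horizontal circles in each of the classes $x$ and $yx^j$.

Let $\tilde S\to S$ be the cover corresponding to $\Delta$, and let $B\subset\tilde S\times S^1$ be the preimage of $B_2$. Then $\Gamma=\pi_1(B)$ is good. Killing the meridians of the link in $\tilde S\times S^1$ gives $\pi_1(\tilde S)\times\mathbb Z$. Killing a longitude of one vertical component then gives $\pi_1(\tilde S)$. Finally, killing longitudes of the horizontal components selected by Lemma 7 gives $G$. All the elements killed are primitive in their cusp subgroups. ∎

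Propositions 6 and 8 prove **Theorem A**. ∎

## 7. Type IIA manifolds

In dimension six, $L=\omega\wedge\,$ is an isomorphism from 2-forms to 4-forms. For any 3-form $\gamma$, the form $dL^{-1}d\gamma$ is closed, and it is primitive because $\omega\wedge dL^{-1}d\gamma=dd\gamma=0$. It equals $\partial_+\partial_-$ applied to the primitive part of $\gamma$. This lets us cut off closed primitive forms.

**Lemma 9.** *Let $\delta$ be a closed primitive 3-form defined near a compact submanifold $P$ and vanishing at every point of $P$. For small $\varepsilon$ there is a closed primitive form $\delta_\varepsilon$ that equals $\delta$ near $P$, is supported in the $\varepsilon$-tube around $P$, and has $C^0$-norm $O(\varepsilon)$.*

*The construction is equivariant under finite groups. If $\delta$ vanishes on the tube over an open subset of $P$, then so does $\delta_\varepsilon$.*

*Proof.* Let $r$ be the distance to $P$, and let $\mathcal I$ be the radial homotopy operator of the tube. Then $\beta=\mathcal I\delta$ is $O(r^2)$ and $d\beta=\delta$. The form $\omega\wedge\beta$ is closed because $\delta$ is primitive. So $\gamma=\mathcal I(\omega\wedge\beta)$ is smooth, is $O(r^3)$, and satisfies $dL^{-1}d\gamma=\delta$. Put
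$$\delta_\varepsilon=dL^{-1}d\big(\chi(r/\varepsilon)\gamma\big),$$
with $\chi$ as in §3. The $C^2$-norm of $\chi(r/\varepsilon)\gamma$ is $O(\varepsilon)$, and all the claims follow. ∎

**Proposition 10.** *Let $N$ be a compact Type IIA orbifold whose isotropy groups are elementary abelian 2-groups. Then $N$ has a resolution $\pi:\tilde N\to N$ with a Type IIA structure. The map $\pi$ induces an isomorphism from $\pi_1(\tilde N)$ to the fundamental group of the underlying space of $N$.*

*Proof.* The isotropy groups lie in $SU(3)$. So the nontrivial ones are $\mathbb Z_2$ or $\mathbb Z_2^2$, acting on $\mathbb C^3$ by diagonal sign changes. The singular set consists of $J$-holomorphic curves, with three branches meeting at each $\mathbb Z_2^2$-point.

*Step 1: making the structure integrable near the singular set.* At each $\mathbb Z_2^2$-point take an equivariant Darboux chart. Apply Lemma 9 to $\delta=\rho(0)-\rho$, and replace $\rho$ by $\rho+\delta_\varepsilon$. Positivity is open, so we obtain a Type IIA structure that is flat near these points.

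Let $P$ be the singular set with smaller neighbourhoods of these points removed. It is a Riemann surface whose boundary lies in the flat charts. Its normal bundle $\nu$ is Hermitian, with fibre $\mathbb C^2/\pm1$, and $\Omega$ identifies the line bundle $\Lambda^2\nu$ with the canonical bundle $K_P$.

Choose a unitary connection on $\nu$ that is the standard flat one near $\partial P$ and induces the Chern connection on $K_P$. Since $P$ is a curve, this connection makes $\nu$ holomorphic. The holomorphic isomorphism $\Lambda^2\nu\cong K_P$ gives a holomorphic volume form $\Omega'$ on the total space. The form
$$\omega'=\omega|_P+\tfrac i2\partial\bar\partial|v|^2$$
is Kähler near the zero section.

Transfer these forms to $N$ by the normal exponential map. The pairs $(\omega',\mathrm{Re}\,\Omega')$ and $(\omega,\rho)$ agree at all points of $P$, and they coincide near $\partial P$. Apply Moser's argument with the primitive $\mathcal I(\omega'-\omega)=O(r^2)$. It gives a local orbifold diffeomorphism $\psi$ with $\psi^*\omega'=\omega$. This map is the identity near $\partial P$, and the identity to first order along $P$.

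The form $\delta=\psi^*\mathrm{Re}\,\Omega'-\rho$ is closed and primitive. It vanishes along $P$ and near $\partial P$. Replace $\rho$ by $\rho+\delta_\varepsilon$ once more. Now, near the whole singular set, $\omega$ is Kähler and $\rho$ is the real part of a holomorphic volume form $\Omega$.

*Step 2: the complex resolution.* In this complex neighbourhood, blow up the reduced singular set. It suffices to examine
$$\mathbb C^3/\mathbb Z_2^2=\{w^2=xyz\},$$
which contains the $\mathbb Z_2$ model. The ideal being blown up is $(w,xy,yz,zx)$. One chart has coordinates $(yz/w,\,zx/w,\,xy/w)$. The other three have coordinates $(x,y,w/xy)$ and its permutations.

All four charts are smooth. In each, $dx\wedge dy\wedge dz/w$ is $\pm2$ times the coordinate volume form. So $\Omega$ lifts to a nowhere vanishing holomorphic form $\tilde\Omega$.

*Step 3: the symplectic form.* Let $E$ be the exceptional divisor. The bundle $\mathcal O(-E)$ is relatively ample. Patch its local Fubini–Study metrics with the trivial metric away from $E$, using a partition of unity from the base. The curvature $\Theta$ is supported near $E$. It is positive on the kernel of the derivative of $\pi$, where we view $\pi$ locally as a map to $\mathbb C^4$.

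The orbifold form $\omega$ dominates a multiple of the Euclidean form of these local embeddings. Hence, for small $\varepsilon$, the current $\pi^*\omega+\varepsilon\Theta$ is strictly positive near $E$. It has continuous local potentials and is smooth off $E$. Richberg's smoothing theorem and the regularised maximum [De, I.5.E] replace it by a smooth Kähler form, without changing it outside a small neighbourhood of $E$.

This Kähler form extends by $\omega$ to a symplectic form on $\tilde N$. The form $\mathrm{Re}\,\tilde\Omega$ extends by $\rho$. Together they are a Type IIA structure.

The fibres of $\pi$ are points, spheres, or three spheres meeting at a point. They are connected and simply connected, so $\pi$ is an isomorphism on $\pi_1$ by the Vietoris theorem [Sm]. ∎

**Proof of Theorem B.** The twistor space $Z$ of $\mathbb H^4$, the sphere bundle of $\Lambda^+$, has a Type IIA structure invariant under orientation-preserving isometries [Xu, PR]. Explicitly, take a local standard frame $\tau_i$ of the pullback of $\Lambda^+$ with $\tau_1$ tautological. Its connection forms $a_i$ satisfy
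$$d\tau_1=a_3\wedge\tau_2-a_2\wedge\tau_3,\qquad da_1+a_2\wedge a_3=\tau_1.$$
The structure is
$$\omega=da_1=\tau_1+a_3\wedge a_2,\qquad \rho=d\tau_1=\mathrm{Re}\big((a_3+ia_2)\wedge(\tau_2+i\tau_3)\big).$$

Panov and Petrunin proved the following ([PP]; see [FP, Theorem 2 and §2.2]). Every finitely presented group $G$ is the fundamental group of the underlying space of a compact oriented hyperbolic orbifold $\mathbb H^4/\Gamma$ whose isotropy groups are subgroups of $\mathbb Z_2^3$.

For this $\Gamma$, the orbifold $N=Z/\Gamma$ satisfies the hypothesis of Proposition 10. The fibres of $N\to\mathbb H^4/\Gamma$ are topological 2-spheres, so $\pi_1(\tilde N)\cong\pi_1(N)\cong G$.

For the second statement, let $\Pi\subset\mathbb H^4$ be a compact right-angled polytope, and let $\Gamma$ be the orientation-preserving subgroup of its reflection group (compare [FP, Theorem 3]). Then $\mathbb H^4/\Gamma$ is the double of $\Pi$, a topological 4-sphere. So $\tilde N$ is simply connected, and the Leray spectral sequence of $N\to S^4$ gives $b_3(N)=0$.

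The singular curves of $N$ are the fibres over the vertices of $\Pi$, together with one curve for each 2-face. The latter consists of the two twistor lifts of the face, joined along their boundary. All these curves $P_i$ are spheres.

We have $R^1\pi_*\mathbb R=0$. The classes of the exceptional divisors identify $R^2\pi_*\mathbb R$ with $\bigoplus_i\mathbb R_{P_i}$. Indeed, their intersection matrix with the curves in a fibre is either $(-2)$ or the invertible $3\times3$ matrix with $1$ on the diagonal and $-1$ elsewhere. Therefore
$$b_3(\tilde N)\le b_3(N)+\sum_i b_1(P_i)=0.$$

The exceptional divisors are linearly independent, so $b_2(\tilde N)$ is at least the number of vertices of $\Pi$. Repeatedly doubling the right-angled 120-cell along facets makes this number arbitrarily large. ∎
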